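\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{step}{Step}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\A{\mathcal{A}}
\def\K{\mathcal{K}}
\def\Q{\mathcal{Q}}
\def\M{\mathcal{M}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}
\def\d{\,\mathrm{d}}
\def\eps{\varepsilon}
\def\one{\mathbf{1}}

\title{Coulomb's law is the borderline case\\ of the ionization conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the many-body Schr\"odinger atom in three dimensions with the force law given by the potential $|x|^{-s}$, $0<s<2$. We prove that a nucleus of charge $Z$ binds at most $Z+C_s$ electrons if $s>1$, whereas the excess charge is at least of order $Z$ if $s<1$. Together with the recent result for $s=1$, this shows that the ionization conjecture holds exactly when $s\ge1$. We also prove that the ionization energy of heavy neutral atoms tends to infinity if $s<1$ and to zero if $1<s<3/2$.
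\end{abstract}

\section{Introduction}

Consider $N$ electrons and a nucleus of charge $Z>0$ at the origin, and suppose that all charges interact through the potential
\[
G(x)=|x|^{-s},\qquad 0<s<2 .
\]
The Hamiltonian is
\[
H_{N,Z}=\sum_{i=1}^N\big(-\Delta_i-ZG(x_i)\big)+\sum_{1\le i<j\le N}G(x_i-x_j),
\]
defined as a quadratic form on $\bigwedge^N(L^2(\R^3)\otimes\C^2)$. Coulomb's law is the case $s=1$, and the restriction $s<2$ makes $H_{N,Z}$ bounded from below for every $Z$. By scaling, the choice of the electron mass only fixes the unit of energy.

Let $E(N,Z)=\inf\operatorname{spec}H_{N,Z}$, with $E(0,Z)=0$. The {\it ionization energy} is
\[
I(N,Z)=E(N-1,Z)-E(N,Z).
\]
By the HVZ theorem (see \cite{Te09}) we have $I(N,Z)\ge0$, and $E(N,Z)$ is an eigenvalue whenever $I(N,Z)>0$. We put $N_c(Z)=\sup\{N: I(N,Z)>0\}$. The {\it ionization conjecture}, in its qualitative form, says that $N_c(Z)-Z$ is bounded.

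For $s=1$ the problem has a long history. Zhislin \cite{Zh60} proved that $N_c\ge Z$, and Ruskai \cite{Ru82} and Sigal \cite{Si82} that $N_c<\infty$. Lieb \cite{Li84} obtained $N_c<2Z+1$ by testing the Schr\"odinger equation with the weight $|x|$. With the weight $|x|^2$, Nam \cite{Na12} obtained $N_c<1.22Z+3Z^{1/3}$, and with $|x|^3$, Hundertmark, Pattakos and Schulz \cite{HPS25} lowered the leading coefficient to $1.1185$.

For large $Z$, Lieb, Sigal, Simon and Thirring \cite{LSST88} showed that $N_c/Z\to1$, and the excess charge was estimated by $O(Z^{5/7})$ in \cite{FS90,SSS90}. Solovej \cite{So03} proved the conjecture in Hartree--Fock theory. The many-body case was settled in a recent preprint of OpenAI \cite{OA26}, where it is also shown that the ionization energy and the radius of neutral atoms lie between two positive universal constants.

The uniform bounds in \cite{So03,OA26} use Newton's theorem and the universal decay of the screened potential, which are special to Coulomb's law. One may therefore ask which force laws give atoms these properties. Our main result answers this question for the excess charge.

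\begin{theorem}[Maximum ionization for power laws]\label{thm:main}
\text{}

{\rm (i)} Let $1<s<2$. There is a constant $C_s$ such that, for every $Z>0$, if $E(N,Z)$ is an eigenvalue of $H_{N,Z}$ then
\[
N\le Z+C_s .
\]

{\rm (ii)} Let $0<s<1$. Then $\liminf_{Z\to\infty}N_c(Z)/Z>1$.
\end{theorem}

In Section 3 we also estimate the ionization energy (Theorems \ref{thm:large} and \ref{thm:small}). As $Z\to\infty$ through the integers, the outcome is as follows.
\begin{center}
\begin{tabular}{c|c|c|c}
 & $N_c-Z$ & $I(Z,Z)$ & \\ \hline
$0<s<1$ & $\ge cZ$ & $\to\infty$ & Theorem \ref{thm:small}\\
$s=1$ & bounded & between $c$ and $C$ & \cite{OA26}\\
$1<s<3/2$ & bounded & $\to0$ & Theorems \ref{thm:main}, \ref{thm:large}\\
$3/2\le s<2$ & bounded & not determined here & Theorem \ref{thm:main}
\end{tabular}
\end{center}
Thus Coulomb's law is the endpoint of the range in which the conjecture holds. It is also the only power law with $s<3/2$ for which heavy atoms have an ionization energy of order one.

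\begin{remark}
The line $s=1$ is quoted from \cite{OA26} and is not used in our proofs. Our constant $C_s$ is not uniform as $s\downarrow1$, and we make no progress on the sharp conjecture $N_c\le Z+1$ for Coulomb atoms. We do not treat molecules.
\end{remark}

\begin{remark}
Zhislin's argument gives $N_c\ge Z$ for all $0<s<2$. Indeed, cutting off an $(N-1)$-electron ground state at radius $L$ costs $O(L^{-2})$. If $N-1<Z$, an electron placed at a large fixed multiple of this radius gains $cL^{-s}$.
\end{remark}

\begin{remark}
For $1<s<3/2$ the radius of the atom grows at least like a power of $Z$ (Theorem \ref{thm:large}). Hence there is no universal decay estimate of the kind used in \cite{So03,OA26}. A divergent radius was found earlier for two-dimensional Coulomb atoms by Nam, Portmann and Solovej \cite{NPS12}. For density functionals with Riesz interactions see \cite{Gr25,LW26}.
\end{remark}

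We now describe the proof of Theorem \ref{thm:main}(i). Write $X=(x_1,\dots,x_N)$, let $\nabla$ be the gradient in all $3N$ variables, and let
\[
\phi_j(X)=ZG(x_j)-\sum_{i\ne j}G(x_i-x_j)
\]
be the potential felt by the $j$-th electron. The starting point is the inequality behind \cite{Li84,Na12}, for a weight that may depend on all the electrons.

\begin{lemma}\label{le:removal}
Let $\Psi$ be a ground state of $H_{N,Z}$. Let $f(X)$ be real, bounded, Lipschitz, and symmetric in the variables other than $x_j$. Then
\[
I(N,Z)\|f\Psi\|^2+\|\nabla_j(f\Psi)\|^2\le\int\big(f^2\phi_j+|\nabla f|^2\big)|\Psi|^2 .
\]
\end{lemma}

We take $f^2=q_j$ and sum over $j$. Think of $q_j$ as a charge placed at $x_j$. If these charges produced the potential $1$ at the nucleus and at every electron, we would have $\sum_jq_j\phi_j=Z-N$. This suggests replacing the powers of $|x_j|$ by an approximate {\it equilibrium measure of the configuration $X$}. The next result shows that this can be done with a total error independent of $Z$.

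\begin{proposition}\label{pro:weights}
Let $1<s<2$, $\eps>0$ and $N\ge Z>0$. There are positive functions $q_j\in C^1(\R^{3N})$, $1\le j\le N$, each symmetric in the variables other than $x_j$, such that
\begin{equation}\label{eq:Q}
\Q:=\sum_jq_j\le C\big(1+\max_j|x_j|\big)^s
\end{equation}
and, for every antisymmetric $\Phi\in H^1$ with compact support,
\begin{multline*}
\sum_j\|\nabla_j(\sqrt{q_j}\,\Phi)\|^2-\int\sum_j\big(q_j\phi_j+2|\nabla\sqrt{q_j}|^2\big)|\Phi|^2\\
\ge\int\Big(\frac{N-Z}4-C+cN^{-\eps}\sum_j\min\{1,|x_j|\Q^{-1/s}\}^{3-s}\Big)|\Phi|^2 .
\end{multline*}
The constants $c,C>0$ depend only on $s$ and $\eps$.
\end{proposition}

For $s>1$ the kernel $G$ is the Green function of a {\it nonlocal} operator with a maximum principle. The nonlocality is used twice. It keeps the weights positive, and it allows their potential to be slightly larger at the electrons than at the nucleus. This surplus pays for the errors due to the discreteness of the electrons. The Pauli principle pays for the gradients of the weights.

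Several ingredients are classical. Weights depending on the whole configuration appear in \cite{Ru82,Si82,LSST88}, and balayage was applied to Coulomb systems by Baxter \cite{Ba80}. Our weights solve a static version of Foldy's multiple scattering equations \cite{Fo45}, and their positivity is an instance of the Beurling--Deny criterion \cite{BD59}.

Section 2 derives Theorem \ref{thm:main}(i) from Proposition \ref{pro:weights}. Section 3 treats the ionization energy and proves Theorem \ref{thm:main}(ii). The weights are constructed in Section 4, and three technical lemmas are proved in the Appendix.

\section{Proof of Theorem \ref{thm:main}(i): the uniform bound}

Throughout, $\rho_\Psi$ is the one-particle density of a normalized state $\Psi$, summed over spin. We write $A\asymp B$ if $cB\le A\le CB$.

\subsection{Proof of Lemma \ref{le:removal}}

Testing the eigenvalue equation with $f^2\Psi$ gives
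\begin{equation}\label{eq:IMS}
\langle f\Psi,(H_{N,Z}-E(N,Z))f\Psi\rangle=\int|\nabla f|^2|\Psi|^2 .
\end{equation}
We have $H_{N,Z}=H_{N-1,Z}-\Delta_j-\phi_j$, where $H_{N-1,Z}$ acts on the variables other than $x_j$. Since $f\Psi$ is antisymmetric in those variables, we may bound $H_{N-1,Z}$ from below by $E(N-1,Z)$. This proves the lemma.

\subsection{Two kinetic energy bounds}

The following bounds will be needed in Sections 3 and 4. Define
\[
r_*=(8N)^{-1/(2-s)},\qquad R_k=2^kr_*\quad(k\ge0).
\]
Hardy's inequality gives
\begin{equation}\label{eq:Hardy}
NG(x)\one(|x|\le r_*)\le Nr_*^{2-s}|x|^{-2}\le\tfrac12(-\Delta).
\end{equation}
Let $\Omega_0=\{|x|<R_0\}$ and $\Omega_k=\{R_{k-1}\le|x|<R_k\}$ for $k\ge1$, and let $m_k(X)$ be the number of electrons in $\Omega_k$. For every antisymmetric $\Xi\in H^1$ one has the local exclusion bound
\begin{equation}\label{eq:exclusion}
\sum_j\int\one(x_j\in\Omega_k)|\nabla_j\Xi|^2\ge R_k^{-2}\int\big(c\,m_k^{5/3}-Cm_k\big)|\Xi|^2 .
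\end{equation}
This is proved as in \cite{DL67}. Split the configuration space according to which electrons lie in $\Omega_k$, and freeze the others. By antisymmetry, $m$ electrons in $\Omega_k$ have kinetic energy at least the sum of the first $m$ Neumann eigenvalues, counted with spin. The $i$-th of these is at least $R_k^{-2}(c\,i^{2/3}-C)$.

We also fix smooth functions $0\le\chi_k\le1$ that equal $1$ on $\Omega_k$, are supported in $\Omega_{k-1}\cup\Omega_k\cup\Omega_{k+1}$, and satisfy $|\nabla\chi_k|\le C/R_k$. Here $\Omega_{-1}=\emptyset$.

\subsection{Proof of Theorem \ref{thm:main}(i)}

We take Proposition \ref{pro:weights} for granted. Let $N\ge Z$ and let $\Psi$ be a normalized ground state. Let $\xi_L(X)=\xi(|X|/L)$, where $0\le\xi\le1$ is smooth, has compact support, and equals $1$ near $0$. Apply Lemma \ref{le:removal} with $f=\sqrt{q_j}\,\xi_L$, use
\[
|\nabla f|^2\le2\xi_L^2|\nabla\sqrt{q_j}|^2+2q_j|\nabla\xi_L|^2,
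\]
and sum over $j$. Then apply Proposition \ref{pro:weights} to $\Phi=\xi_L\Psi$. By (\ref{eq:Q}), $\Q|\nabla\xi_L|^2\le CL^{s-2}$ for $L\ge1$. Letting $L\to\infty$ we obtain, by Fatou's lemma,
\begin{equation}\label{eq:master}
\frac{N-Z}4+\int\Big(I(N,Z)\,\Q+cN^{-\eps}\sum_j\min\{1,|x_j|\Q^{-1/s}\}^{3-s}\Big)|\Psi|^2\le C .
\end{equation}
The integral is non-negative, so $N\le Z+4C$.

\section{The ionization energy}

In this section $\beta=1/(3(2-s))$, so that $Z^{-\beta}$ is the Thomas--Fermi length.

\subsection{Exponents above one}

The integral in (\ref{eq:master}), which we have just dropped, forces heavy atoms to be large.

\begin{theorem}[Large and weakly bound atoms]\label{thm:large}
Let $1<s<3/2$ and
\[
0<\theta<\theta_s:=\frac{3-2s}{3(2-s)(3-s)} .
\]
If $Z$ is large enough, then $I(N,Z)\le Z^{-s\theta}$ for all $N\ge Z$. Moreover, in any ground state with $N\ge Z$, the probability that $\max_j|x_j|\ge Z^\theta$ tends to $1$ as $Z\to\infty$.
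\end{theorem}

\begin{proof}
If there is no ground state then $I(N,Z)=0$. So let $\Psi$ be a normalized ground state, in which case $Z\le N\le Z+C$. We first show that
\begin{equation}\label{eq:inner}
\int_{|x|<r}\rho_\Psi\le C(Nr^{2-s})^{3/2}\qquad\text{for all }r\ge r_* .
\end{equation}
Let $\overline m_k=\int_{\Omega_k}\rho_\Psi$ and $b_k=(NR_k^{2-s})^{3/2}$. Apply Lemma \ref{le:removal} with $f=\chi_k(x_j)$ and $\phi_j\le NG(x_j)$, and sum over $j$. The attraction in $|x|\le r_*$ is absorbed by (\ref{eq:Hardy}), and $R_k^{-2}\le8NR_k^{-s}$. Hence (\ref{eq:exclusion}) and Jensen's inequality give
\[
\overline m_k^{5/3}\le Cb_k^{2/3}(\overline m_{k-1}+\overline m_k+\overline m_{k+1}).
\]
The finite number $M=\sup_k\overline m_k/b_k$ therefore satisfies $M^{5/3}\le CM$. Summing the resulting bound $\overline m_k\le Cb_k$ proves (\ref{eq:inner}).

Now fix a small $\eps>0$ and take $r=Z^{-\beta-\eps}$. The right side of (\ref{eq:inner}) is then $o(Z)$. By Markov's inequality and (\ref{eq:master}), with probability $1-o(1)$ at least $N/2$ electrons satisfy $|x_j|\ge r$, and
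\[
\sum_j\min\{1,|x_j|\Q^{-1/s}\}^{3-s}\le Z^{2\eps}.
\]
On this event $(r\Q^{-1/s})^{3-s}\le2Z^{2\eps-1}$. Since $\theta_s=(3-s)^{-1}-\beta$, it follows that $\Q^{1/s}\ge cZ^{\theta_s-3\eps}$. Choose $3\eps<\theta_s-\theta$. The bound on $\max_j|x_j|$ now follows from (\ref{eq:Q}), and the bound on $I(N,Z)$ from (\ref{eq:master}).
\end{proof}

\subsection{Exponents below one}

For $s<1$ a spherical shell screens less than its own charge, so a neutral atom still attracts electrons. The following result contains Theorem \ref{thm:main}(ii).

\begin{theorem}[Macroscopic excess charge]\label{thm:small}
Let $0<s<1$. There are constants $\Lambda>1$ and $c>0$ such that, for all large $Z$,
\[
I(N,Z)\ge cZ^{1+s\beta}\qquad\text{whenever }1\le N\le\Lambda Z .
\]
\end{theorem}

After the scaling $x\mapsto Z^{-\beta}x$, the operator $Z^{-1-s\beta}H_{N,Z}$ becomes
\[
\cH_N=\sum_i\big(-h^2\Delta_i-G(x_i)\big)+Z^{-1}\sum_{i<j}G(x_i-x_j),\qquad h=Z^{-1/3}.
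\]
The corresponding Thomas--Fermi functional is
\[
\mathcal E(\rho)=\frac35c_{\rm TF}\int\rho^{5/3}-\int G\rho+\frac12\int\rho\,(G*\rho),\qquad c_{\rm TF}=(3\pi^2)^{2/3},
\]
defined for $0\le\rho\in L^1\cap L^{5/3}$. It is strictly convex, and $G\in L^{5/2}+L^p$ for $3/s<p<\infty$. Hence, by the direct method as in \cite{LS77}, it has a unique minimizer $\rho_\lambda$ under the constraint $\int\rho\le\lambda$. For $\lambda>0$ this minimizer is radial and non-zero, and
\[
c_{\rm TF}\rho_\lambda^{2/3}=(\varphi_\lambda-\mu)_+,\qquad\varphi_\lambda=G-G*\rho_\lambda .
\]
Here $\mu\ge0$, and $\int\rho_\lambda=\lambda$ if $\mu>0$. We need the usual semiclassical limit (compare \cite{LS77,FLS18}), whose proof we recall in the Appendix.

\begin{lemma}\label{le:TF}
Let $Z\to\infty$ and $N/Z\to\lambda>0$, and assume that $\mu>0$. If $\Psi$ is a normalized ground state of $\cH_N$, then $Z^{-1}\int\zeta\rho_\Psi\to\int\zeta\rho_\lambda$ for every continuous $\zeta$ vanishing at infinity.
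\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We first show that $\mu=0$ implies $\int\rho_\lambda>1$. For $t\le r=|x|$, the mean of $G(x-y)$ over the sphere $|y|=t$ equals
\[
\frac1{2rt}\int_{r-t}^{r+t}v^{1-s}\d v\le r^{-s}(1-ct^2/r^2),
\]
by the strict concavity of $v^{1-s}$. Exchanging $r$ and $t$, we see that the mean is at most $(1-c)r^{-s}$ when $t\ge r$. So if $\int\rho_\lambda\le1$, then
\[
\varphi_\lambda(x)\ge c|x|^{-s}m(|x|),\qquad m(r):=\int\min\{1,|y|^2/r^2\}\rho_\lambda(y)\d y .
\]
The function $r^2m(r)$ is positive and non-decreasing. If also $\mu=0$, then
\[
m(r)\ge\int_{r<|y|<2r}\rho_\lambda\ge cr^3\big(r^{-s}m(r)\big)^{3/2}.
\]
This gives $r^2m(r)\le Cr^{3s-4}\to0$ as $r\to\infty$, a contradiction.

When $\mu=0$, the density $\rho_\lambda$ is the unique unconstrained minimizer of $\mathcal E$. We have shown that such a minimizer, if it exists, has mass larger than $1$. Hence there is $\Lambda>1$ such that $\mu>0$ for all $0<\lambda\le\Lambda$.

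Suppose that the theorem fails for this $\Lambda$. Then along a sequence $Z\to\infty$ the minimum of $Z^{-1-s\beta}I(n,Z)$ over $1\le n\le\Lambda Z$ tends to $0$. Let $N+1$ be the first index at which the minimum is attained. Either $N=0$ or $I(N,Z)>0$, so $\cH_N$ has a normalized ground state $\Psi$, with energy $e$. We may assume that $N/Z\to\lambda\in[0,\Lambda]$. For $\lambda=0$ the conclusion of Lemma \ref{le:TF} holds trivially, with $\rho_0=0$ and $\varphi_0=G$.

The function $\varphi_\lambda$ is continuous away from the origin and takes all positive values. Hence there are $p_0>0$ and a closed ball, not containing the origin, on which $\rho_\lambda=0$ and $\varphi_\lambda\ge2p_0^2$. Let $\chi$ be real, smooth, $L^2$-normalized and supported in this ball. We shall add an electron in the orbital $f_p=\chi(x)e^{ip\cdot x/h}$, with spin up.

Let $a_p=a(f_p)$ be the annihilation operator and put
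\[
\mathcal R(p)=\langle a_p\Psi,(\cH_{N-1}-e)a_p\Psi\rangle\ge0,
\]
with $\mathcal R=0$ if $N=0$. Plancherel's theorem and the rescaled identity (\ref{eq:IMS}) give
\[
\int_{\R^3}\mathcal R(p)\d p\le(2\pi h)^3\int\big(\chi^2G+h^2|\nabla\chi|^2\big)\rho_\Psi .
\]
The right side tends to $0$ by Lemma \ref{le:TF}. So we can choose $p=p(Z)$ with $|p|\le p_0$ and $\mathcal R(p)\to0$. With $\cH=\bigoplus_n\cH_n$, the eigenvalue equation yields the familiar identity
\[
\langle a_p^*\Psi,(\cH_{N+1}-e)a_p^*\Psi\rangle=\mathcal R(p)+\big\langle\Psi,\{a_p,[\cH,a_p^*]\}\Psi\big\rangle .
\]
By the anticommutation relations, the last term equals
\[
\big\langle f_p,(-h^2\Delta-G+Z^{-1}G*\rho_\Psi)f_p\big\rangle
\]
minus an exchange term, which is non-negative because $G$ is positive definite. By Lemma \ref{le:TF} with $\zeta=G*\chi^2$, the last display is $p^2-\int\chi^2\varphi_\lambda+o(1)\le-p_0^2+o(1)$. Since $\|a_p^*\Psi\|\le1$, we conclude that $Z^{-1-s\beta}I(N+1,Z)\ge p_0^2-o(1)$. This contradicts the choice of $N$.
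\end{proof}

\section{Proof of Proposition \ref{pro:weights}: Construction of the weights}

In this section $1<s<2$ and $\alpha=3-s\in(1,2)$. We use four parameters, fixed in the following order. First, $\gamma=1/400$. Next, $c_0\in(0,1]$ is chosen in Step \ref{st:max} and depends only on $s$. Then
\[
\delta=\min\{c_0\gamma/48,\ (s-1)/4,\ \eps\}.
\]
Finally, $n_0$ is taken sufficiently large in terms of $s$ and $\delta$. Until the conclusion of the proof, {\it the constants $c,C$ may depend on $s$ and $\delta$, but not on $n_0$, $N$, $Z$ or $X$}.

\subsection{Smeared charges}

Recall \cite{La72} that $G$ is the fundamental solution of a multiple of $(-\Delta)^{\alpha/2}$, namely of
\[
\cL v(x)={\rm p.v.}\int\big(v(x)-v(y)\big)J(x-y)\d y,\qquad J(x)=c_s|x|^{-3-\alpha},
\]
with a suitable $c_s>0$. The next lemma, proved in the Appendix, is our substitute for Newton's theorem.

\begin{lemma}\label{le:kernel}
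There is a smooth radial probability density $g$ with
\[
g(x)\asymp(1+|x|)^{-3-\alpha},\qquad|\nabla g(x)|\le Cg(x)/(1+|x|),
\]
whose potential $G_1=G*g$ has the following properties. It is smooth and positive, $G_1\le G$ with equality for $|x|\ge1$, and
\[
G_1(0)-G_1(x)\ge c\min\{1,|x|^2\}.
\]
The function $\kappa=sG_1+x\cdot\nabla G_1$ is non-negative, vanishes for $|x|\ge1$, and is positive at $0$.
\end{lemma}

Put $g_\ell=\ell^{-3}g(\cdot/\ell)$, $G_\ell=\ell^{-s}G_1(\cdot/\ell)$ and $\kappa_\ell=\ell^{-s}\kappa(\cdot/\ell)$. Then $\cL G_\ell=g_\ell$, $\kappa_\ell=-\ell\,\partial_\ell G_\ell$, and
\begin{equation}\label{eq:doubling}
cA^{-3}g_\ell\le g_{A\ell}\le CA^\alpha g_\ell\qquad\text{for all }A\ge1 .
\end{equation}

\subsection{Definition of the weights}

Fix $X$. Let $r_j=(|x_j|^2+r_*^2)^{1/2}$, and count the electrons outside radius $r$ by
\[
n(r)=n_0+\sum_i\frac{r_i^2}{r_i^2+r^2},\qquad n_j=n(r_j).
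\]
The function $n(r)$ decreases and $r^2n(r)$ increases. At most $(1+A^2)n(r)$ electrons have $r_i\ge r/A$. The electron with the $k$-th largest radius has $n_j\ge n_0+k/2$, and therefore
\begin{equation}\label{eq:sum}
\sum_jn_j^{-1-\delta/2}\le Cn_0^{-\delta/2}.
\end{equation}
We also set
\[
F_j=n_j^{1-\delta}r_j^{-s},\qquad t_j(\ell)=\sum_{i\ne j}\kappa_\ell(x_i-x_j).
\]

To each electron we attach a family of smeared charges. They are indexed by the set $\A=\{1,\dots,N\}\times([\delta,\gamma]\cup\{*\})$. The measure $\mathrm{d}a$ on $\A$ gives mass $1$ to each point $(j,*)$, and on each interval it is $\mathrm{d}\pi(\tau)=\mathrm{d}\tau/(\gamma-\delta)$. Each $a\in\A$ has a center $y_a$, a radius $\ell_a$ and a strength $\lambda_a$:
\[
\begin{array}{llll}
a=(j,\tau):\quad & y_a=x_j,\quad & \ell_a=r_jn_j^{-\tau},\quad & \lambda_a=c_0/(F_j+t_j(\ell_a)),\\[1mm]
a=(j,*): & y_a=0, & \ell_a=r_j, & \lambda_a=r_j^sn_j^{-1-\delta/2}.
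\end{array}
\]
In both cases we write $r_a=r_j$, $n_a=n_j$, $g_a=g_{\ell_a}(\cdot-y_a)$ and $G_a=G*g_a$.

For $a=(j,\tau)$ and large $n_0$ we have $\ell_a\le r_j/2$. So at most $5n_j$ electrons lie within distance $\ell_a$ of $x_j$, and
\begin{equation}\label{eq:t}
\ell_a^{-s}\le F_j,\qquad t_j(\ell_a)\le Cn_j^{1+2\tau}r_j^{-s}.
\end{equation}

The bounded kernel $M_{ab}=\langle g_a,G_b\rangle$ defines a non-negative operator $M$ on $L^2(\A)$, because $G$ is positive definite. Hence $\lambda^{-1}+M$ is invertible. We define
\[
(q_a)_{a\in\A}=(\lambda^{-1}+M)^{-1}1,\qquad q_j=\int q_{j,\tau}\d\pi(\tau).
\]
The $q_j$ are the weights of Proposition \ref{pro:weights}. They are $C^1$ in $X$, since $\lambda$ and $M$ are, and they are permuted along with the electrons. The associated potentials are
\[
w=\sum_j\int q_{j,\tau}G_{j,\tau}\d\pi(\tau),\qquad D=\sum_jq_{j,*}G_{r_j},\qquad u=1-w-D .
\]
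The charges $q_{j,*}$ are auxiliary. Their potential $D$ peaks at the nucleus, and this produces the surplus mentioned in the introduction.

The definition of $q_a$ says that
\[
q_a=\lambda_au_a,\qquad u_a:=\langle g_a,u\rangle .
\]
Equivalently, $(\cL+B)u=0$, where $B$ is the operator with kernel
\[
B(x,y)=\int\lambda_ag_a(x)g_a(y)\d a .
\]
In the same way, for $b\in\A$ we solve $(\lambda^{-1}+M)p=(M_{ab})_a$ and put $v_b=G_b-\int p_aG_a\d a$. Then $p_a=\lambda_a\langle g_a,v_b\rangle$ and $(\cL+B)v_b=g_b$.

Finally, let $\overline u(r)=\langle g_r,u\rangle$. The gain and the cost in our estimates will be measured by
\[
\M=\sum_j\overline u(r_j)\,n_j^{-\delta/2},\qquad\K=\sum_j\overline u(r_j)\,r_j^{s-2}n_j^{-1+16\gamma}.
\]

\subsection{Estimates}

\begin{step}\label{st:max}
If $c_0$ is small and $n_0$ is large, then $0\le u\le1$ and $q_a>0$. Moreover, for every $b\in\A$,
\begin{equation}\label{eq:v}
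0\le u_bv_b\le C\ell_b^{-s}u,\qquad\int\lambda_a\langle g_a,v_b\rangle\d a\le1 .
\end{equation}
\end{step}

\begin{proof}
We first prove that $B(x,y)\le\frac12J(x-y)$. One of the points $x,y$ is at distance at least $|x-y|/2$ from $y_a$, so
\begin{equation}\label{eq:gg}
g_a(x)g_a(y)\le C\ell_a^\alpha\big(g_a(x)+g_a(y)\big)J(x-y).
\end{equation}
It therefore suffices to make $\omega(x)=\int\lambda_a\ell_a^\alpha g_a(x)\d a$ uniformly small. Fix $x$, let $r=(|x|^2+r_*^2)^{1/2}$, and recall that $s+\alpha=3$. There are three kinds of terms.

For $a=(j,*)$ the integrand is at most $Cn_j^{-1-\delta/2}$.

For $a=(j,\tau)$ with $r_j\notin[r/2,2r]$ we have $|x-x_j|\ge|r-r_j|\ge r_j/2$. The integrand is then at most
\[
CF_j^{-1}\ell_a^{2\alpha}r_j^{-3-\alpha}=Cn_j^{-1+\delta-2\alpha\tau}\le Cn_j^{-1-\delta}.
\]

For the remaining electrons fix $\tau$. Their radii $\ell_{j,\tau}$ are all within a factor $8$ of $\ell=r\,n(r)^{-\tau}$. Tile $\R^3$ by cubes whose side is a small fixed multiple of $\ell$. If a cube contains $m$ of these electrons, then each of them has $F_j+t_j(\ell_{j,\tau})\ge cm\ell^{-s}$, by (\ref{eq:t}) and $\kappa(0)>0$. A cube with center $z$ thus contributes at most $Cc_0(1+|x-z|/\ell)^{-3-\alpha}$. The sum over all cubes is at most $C'c_0$, where $C'$ depends only on $s$.

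By (\ref{eq:sum}) we get $\omega\le C'c_0+Cn_0^{-\delta/2}$. The constant in (\ref{eq:gg}) also depends only on $s$. So we can fix $c_0$ in terms of $s$ such that $B\le\frac12J$ for all large $n_0$.

The bound $0\le B\le J$ implies a {\it maximum principle}: if $v$ is smooth, has a finite non-negative limit at infinity, and $(\cL+B)v\ge0$, then $v\ge0$. Indeed, at a negative minimum $x$ we would have
\[
(\cL+B)v(x)=\int\big(J(x-y)-B(x,y)\big)\big(v(x)-v(y)\big)\d y+v(x)\int B(x,y)\d y<0 .
\]
Hence $u\ge0$ and $v_b\ge0$. As $u\to1$ at infinity, we get $q_a>0$, and then $u\le1$. Likewise $p_a\ge0$, and so $v_b\le G_b$. Multiplying $v_b\ge0$ by $|x|^s$ and letting $|x|\to\infty$ gives $\int p_a\d a\le1$. This is the second bound in (\ref{eq:v}).

For the first bound we add one more charge. Let $B'=B+\lambda'|g_b\rangle\langle g_b|$ with $\lambda'=c\,\ell_b^s$. By (\ref{eq:gg}) we have $B'\le J$ if $c$ is small, so the maximum principle holds for $\cL+B'$ as well. The function
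\[
u'=u-\frac{u_b}{1/\lambda'+\langle g_b,v_b\rangle}\,v_b
\]
solves $(\cL+B')u'=0$, and hence $u'\ge0$. Since $\langle g_b,v_b\rangle\le\sup G_b\le C\ell_b^{-s}$, the claim follows.
\end{proof}

\begin{step}\label{st:size}
If $n_0$ is large, then $D\le D(0)\le1/2$. For all $a\in\A$ and $r>0$,
\begin{gather}
c\,n_a^{-1-4\gamma}\le\frac{q_a}{r_a^s\,\overline u(r_a)}\le Cn_a^{-1+4\gamma},\label{eq:size}\\
\sum_{j:\,r_j\le r}q_jr_j^{-s}\le C\overline u(r),\label{eq:mass}\\
\overline u(r)\ge c\min\{1,r\Q^{-1/s}\}^\alpha .\label{eq:lower}
\end{gather}
\end{step}

\begin{proof}
We have $q_{j,*}=r_j^sn_j^{-1-\delta/2}\overline u(r_j)$. This gives (\ref{eq:size}) for $a=(j,*)$ and, by (\ref{eq:sum}), the bound on $D$.

Let $a=(j,\tau)$. By (\ref{eq:t}), $c\,n_j^{-1-2\gamma}\le\lambda_ar_j^{-s}\le n_j^{-1+\delta}$. Since $|x_j|\le r_j$, we have $g_{r_j}(\cdot-x_j)\asymp g_{r_j}$. Hence (\ref{eq:doubling}) and $u\ge0$ give $c\,n_j^{-2\gamma}\le u_a/\overline u(r_j)\le Cn_j^{3\gamma}$. Multiplying the two bounds proves (\ref{eq:size}).

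Next, from $u=1-\int q_aG_a\d a$ we get
\begin{equation}\label{eq:ubar}
\overline u(r)=u(0)+\int q_a\langle g_a,G-G_r\rangle\d a,
\end{equation}
where all terms are non-negative. If $a=(j,\tau)$ and $r_j\le r$, then $\langle g_a,G\rangle=G_{\ell_a}(x_j)\ge cr_j^{-s}$, while $\langle g_a,G_{Ar}\rangle\le CA^{-s}r_j^{-s}$. For a large constant $A$, the left side of (\ref{eq:mass}) is therefore at most $C\overline u(Ar)$, and (\ref{eq:mass}) follows from (\ref{eq:doubling}).

Finally, $1-\overline u(r)\le\Q\,G_r(0)+D(0)$. So $\overline u(r)\ge1/4$ when $r^s\ge C\Q$. For smaller $r$ we use (\ref{eq:doubling}) to obtain (\ref{eq:lower}).
\end{proof}

We turn to the potential energy. We may assume that the $x_j$ are distinct and non-zero. The part of the repulsion that is lost by smearing is
\[
S_j(\ell)=\sum_{i\ne j}(G-G_\ell)(x_i-x_j)\ge0 .
\]
An electron with many close neighbors has small strengths $\lambda_{j,\tau}$, but it feels a large repulsion $S_j$. The next lemma, proved in the Appendix, makes this precise. It is the reason for using a whole range of radii.

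\begin{lemma}\label{le:scales}
If $n_0$ is large, then for every $j$,
\[
\int\lambda_{j,\tau}\Big(S_j(\ell_{j,\tau})+\frac8{c_0}F_j\Big)\d\pi(\tau)\ge1 .
\]
\end{lemma}

\begin{step}\label{st:potential}
If $n_0$ is large, then
\[
\sum_jq_j\phi_j\le-\frac{N-Z}4-\frac N2u(0)-c\M+Cn_0+C\K+N\sum_jq_jG(x_j)\one(|x_j|\le r_*).
\]
\end{step}

\begin{proof}
The function $1-u$ is the potential of a positive charge, and $G_\ell\le G$. Hence $u(x_j)\le u_{j,\tau}$, that is, $q_{j,\tau}\ge\lambda_{j,\tau}u(x_j)$. By Lemma \ref{le:scales} and (\ref{eq:t}),
\begin{align*}
\sum_jq_j\sum_{i\ne j}G(x_i-x_j)
&=\sum_iw(x_i)+\sum_j\int q_{j,\tau}\big(S_j(\ell_{j,\tau})-G_{\ell_{j,\tau}}(0)\big)\d\pi(\tau)\\
&\ge\sum_i\big(w(x_i)+u(x_i)\big)-C\sum_jq_jF_j\\
&=N-\sum_iD(x_i)-C\sum_jq_jF_j .
\end{align*}
If $|x_j|>r_*$, then $\ell_{j,\tau}\le r_j/2\le|x_j|$, and so $G_{j,\tau}(0)=G(x_j)$. Therefore
\[
Z\sum_jq_jG(x_j)\le Zw(0)+N\sum_jq_jG(x_j)\one(|x_j|\le r_*).
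\]
Since $w(0)=1-u(0)-D(0)$, the main terms combine to
\[
Zw(0)-N+\sum_iD(x_i)=-(N-Z)w(0)-Nu(0)-\sum_i\big(D(0)-D(x_i)\big).
\]
We have $w(0)\ge\frac12w(0)\ge\frac14-\frac12u(0)$. So the first two terms on the right add up to at most $-\frac14(N-Z)-\frac N2u(0)$. It remains to prove that
\begin{align}
\sum_i\big(D(0)-D(x_i)\big)&\ge c\M-Cn_0-C\K,\label{eq:gain}\\
\sum_jq_jF_j&\le Cn_0+Cn_0^{-\delta/2}\M .\label{eq:loss}
\end{align}

By Lemma \ref{le:kernel}, the left side of (\ref{eq:gain}) is at least
\[
c\sum_j\overline u(r_j)n_j^{-1-\delta/2}\sum_i\frac{|x_i|^2}{r_i^2+r_j^2}
\ge c\sum_j\overline u(r_j)n_j^{-1-\delta/2}\Big(n_j-n_0-\frac{Nr_*^2}{r_j^2}\Big).
\]
Now (\ref{eq:gain}) follows from (\ref{eq:sum}) and $Nr_*^2r_j^{-2}\le Nr_*^{2-s}r_j^{s-2}\le r_j^{s-2}$.

For (\ref{eq:loss}) we insert the definition of $n_j$ and get
\[
\sum_jq_jF_j\le n_0\sum_jq_jr_j^{-s}+\sum_i\sum_jq_jr_j^{-s}n_j^{-\delta}\frac{r_i^2}{r_i^2+r_j^2}.
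\]
The first term is at most $Cn_0$, by (\ref{eq:mass}). In the second term fix $i$. By (\ref{eq:mass}), the electrons with $r_j\le r_i$ contribute at most $C\overline u(r_i)n_i^{-\delta}$. Those with $2^{k-1}r_i<r_j\le2^kr_i$, $k\ge1$, have $n_j\ge4^{-k}n_i$. By (\ref{eq:mass}) and (\ref{eq:doubling}) they contribute at most
\[
C\,2^{k(\alpha+2\delta-2)}\,\overline u(r_i)n_i^{-\delta}.
\]
This is summable in $k$ because $2\delta<s-1$. Since $n_i^{-\delta}\le n_0^{-\delta/2}n_i^{-\delta/2}$, we obtain (\ref{eq:loss}).
\end{proof}

\begin{step}\label{st:gradient}
We have
\[
\sum_j\big(|\nabla\sqrt{q_j}|^2+q_jr_j^{-2}\big)+\int q_a\ell_a^{-2}\d a\le C\K .
\]
\end{step}

\begin{proof}
The terms without derivatives are bounded by (\ref{eq:size}). For a partial derivative $\partial$ with respect to one of the $3N$ coordinates of $X$, put
\[
\sigma_a^\partial=|\partial\log\lambda_a|+|\partial\log\ell_a|+\ell_a^{-1}|\partial y_a|,\qquad\sigma_a^2=\sum_\partial(\sigma_a^\partial)^2 .
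\]
At fixed $r$ we have $|\nabla n(r)|^2\le4n(r)/r^2$, and also $|rn'(r)|\le2n(r)$. Hence the gradients of $\log r_j$, $\log n_j$, $\log F_j$ and $\log\ell_{j,\tau}$ are all at most $C/r_j$. The sum $t_j(\ell_a)$ has at most $5n_j$ terms with non-zero gradient, and each of these gradients is at most $C\ell_a^{-s-1}$. Thus $|\nabla t_j(\ell_a)|\le Cn_j^{4\gamma}F_j/r_j$. Altogether,
\begin{equation}\label{eq:sigma}
\sigma_a\le Cn_a^{4\gamma}/r_a\qquad\text{for all }a\in\A .
\end{equation}

Lemma \ref{le:kernel} gives $|\partial g_a|\le C\sigma_a^\partial g_a$. Differentiating $(\cL+B)u=0$, we find
\[
|(\cL+B)\partial u|=|(\partial B)u|\le C\int\sigma_b^\partial q_bg_b\d b .
\]
The function $\partial u$ is smooth in $x$ and vanishes at infinity. So the maximum principle gives
\[
|\partial u|\le C\int\sigma_b^\partial q_bv_b\d b .
\]
On the other hand, $\lambda_b\ell_b^{-s}\le n_b^{-1+3\gamma}$. By (\ref{eq:v}) and (\ref{eq:sum}),
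\[
\int n_b^{-4\gamma}q_bv_b\d b\le Cu\int n_b^{-4\gamma}\lambda_b\ell_b^{-s}\d b\le Cu .
\]
We apply the Cauchy--Schwarz inequality and sum over $\partial$. This yields
\[
\sum_\partial|\partial u|^2\le CuV,\qquad V:=\int n_b^{4\gamma}\sigma_b^2q_bv_b\d b .
\]
Differentiating $q_a=\lambda_a\langle g_a,u\rangle$ and using $\langle g_a,\sqrt{uV}\rangle^2\le u_a\langle g_a,V\rangle$, we obtain
\[
\frac{|\nabla q_a|^2}{q_a}\le C\sigma_a^2q_a+C\lambda_a\langle g_a,V\rangle .
\]
We integrate over $a$ and use the second bound in (\ref{eq:v}). By the Cauchy--Schwarz inequality in $\tau$,
\[
\sum_j|\nabla\sqrt{q_j}|^2\le\int\frac{|\nabla q_a|^2}{4q_a}\d a\le C\int n_b^{4\gamma}\sigma_b^2q_b\d b .
\]
By (\ref{eq:sigma}) and (\ref{eq:size}), this is at most $C\K$.
\end{proof}

The next step is the only place in this section where the Pauli principle enters.

\begin{step}\label{st:Pauli}
Let $\Phi$ be as in Proposition \ref{pro:weights} and put $T=\sum_j\|\nabla_j(\sqrt{q_j}\,\Phi)\|^2$. If $n_0$ is large, then
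\[
\int\K|\Phi|^2\le Cn_0^{-1/20}\Big(T+\int Nu(0)|\Phi|^2\Big).
\]
\end{step}

\begin{proof}
We use the shells of Section 2.2. Let $\nu_k=n(R_k)$ and $e_k=\overline u(R_k)R_k^{s-2}$. There are at most $C\nu_k$ electrons in the support of $\chi_k$. They satisfy $r_j\asymp R_k$, $n_j\asymp\nu_k$ and $\overline u(r_j)\asymp\overline u(R_k)$. Consider the symmetric function
\[
W_k(X)=\nu_k^{-1-8\gamma}\sum_j\chi_k(x_j)^2q_j .
\]
By (\ref{eq:size}),
\[
W_k\le Cq_j\quad\text{if }x_j\in\Omega_k,\qquad R_k^{-2}W_k\ge c\,e_km_k\nu_k^{-2-12\gamma}.
\]
The function $\sqrt{W_k}$ is the Euclidean norm of the vector $(\nu_k^{-1/2-4\gamma}\chi_k(x_j)\sqrt{q_j})_j$. It is therefore locally Lipschitz, and $\sum_k|\nabla\sqrt{W_k}|^2\le C\K$ by Step \ref{st:gradient}. Also $\sum_kR_k^{-2}m_kW_k\le C\sum_jq_jr_j^{-2}\le C\K$.

Now apply (\ref{eq:exclusion}) to $\Xi=\sqrt{W_k}\,\Phi$ and sum over $k$. With
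\[
\mathcal P=\sum_ke_km_k^{8/3}\nu_k^{-2-12\gamma}
\]
we obtain, using Step \ref{st:gradient} once more,
\begin{equation}\label{eq:P}
\int\mathcal P|\Phi|^2\le C\sum_j\int q_j|\nabla_j\Phi|^2+C\int\K|\Phi|^2\le CT+C\int\K|\Phi|^2 .
\end{equation}

Since $\gamma=1/400$, we have $\K\le C\sum_ke_km_k\nu_k^{-0.96}$ and $2+12\gamma=2.03$. If $m_k\le\nu_k^{0.9}$, then $m_k\nu_k^{-0.96}\le\nu_k^{-0.06}$. Otherwise $m_k\nu_k^{-0.96}\le m_k^{8/3}\nu_k^{-2.46}$. As $\nu_k\ge n_0$, it follows that
\begin{equation}\label{eq:K}
\K\le Cn_0^{-1/20}\Big(\mathcal P+\sum_ke_k\Big).
\end{equation}
To bound the last sum, note that
\[
\sum_kR_k^{s-2}(G-G_{R_k})(x)\le|x|^{-s}\sum_{R_k>|x|}R_k^{s-2}\le C|x|^{-2}
\]
and that $\langle g_a,|x|^{-2}\rangle\le C\ell_a^{-2}$. By (\ref{eq:ubar}) and Step \ref{st:gradient},
\begin{equation}\label{eq:e}
\sum_ke_k\le Cr_*^{s-2}u(0)+C\int q_a\ell_a^{-2}\d a\le CNu(0)+C\K .
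\end{equation}
Combining (\ref{eq:P}), (\ref{eq:K}) and (\ref{eq:e}) gives
\[
\int\K|\Phi|^2\le Cn_0^{-1/20}\Big(T+\int\big(Nu(0)+\K\big)|\Phi|^2\Big).
\]
All terms are finite. For large $n_0$ the last one can be absorbed into the left side.
\end{proof}

\subsection{Conclusion}

By Steps \ref{st:potential} and \ref{st:gradient} and by (\ref{eq:Hardy}), the left side of the inequality in Proposition \ref{pro:weights} is at least
\[
\frac T2+\int\Big(\frac{N-Z}4+\frac N2u(0)+c\M-Cn_0-C\K\Big)|\Phi|^2 .
\]
We now fix $n_0$ so large that, by Step \ref{st:Pauli}, the term $C\K$ is dominated by $T/2$ and $Nu(0)/2$. From here on the constants may depend on $n_0$. Since $n_j\le(n_0+1)N$ and $\delta\le\eps$, the bound (\ref{eq:lower}) gives
\[
\M\ge cN^{-\eps}\sum_j\min\{1,|x_j|\Q^{-1/s}\}^{3-s}.
\]
This proves the inequality. Finally, (\ref{eq:mass}) gives $\Q\le C\max_jr_j^s$, which implies (\ref{eq:Q}) because $r_*\le1$. The proof of Proposition \ref{pro:weights} is complete.

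\section*{Appendix: Technical lemmas}

\begin{proof}[Proof of Lemma \ref{le:TF}]
Let $\varrho\ge0$ be smooth, with compact support and mass $\lambda$, and let $\varrho_Z=N\varrho/(\lambda Z)$. Fill the region $p^2\le c_{\rm TF}\varrho_Z(x)^{2/3}$ of phase space with coherent states of width $\sqrt h$ and both spins. This gives a one-particle density matrix $0\le\Gamma\le1$ of trace $N$. Lieb's variational principle \cite{Li81} says that, for a repulsive interaction, the Hartree--Fock energy of any such $\Gamma$ bounds the ground state energy from above. Dropping the exchange term, we get $\inf\operatorname{spec}\cH_N\le Z(\mathcal E(\varrho)+o(1))$. Letting $\varrho\to\rho_\lambda$ in $L^1\cap L^{5/3}$ gives
\[
\limsup Z^{-1}\langle\Psi,\cH_N\Psi\rangle\le\mathcal E(\rho_\lambda).
\]

The kernel $P_\ell(x)=(\ell^2+|x|^2)^{-s/2}$ is positive definite and $P_\ell\le G$. Hence
\[
Z^{-1}\sum_{i<j}G(x_i-x_j)\ge\sum_i(P_\ell*\rho_\lambda)(x_i)-\frac Z2\int\rho_\lambda(G*\rho_\lambda)-\frac N{2Z\ell^s}.
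\]
For $t\in\R$ let $U=(G-P_\ell*\rho_\lambda-\mu+t\zeta)_+$. It belongs to $L^{5/2}$ because $s<1$ and $\mu>0$. By Weyl's law (\cite{LL01}, Chap.~12), the sum of the negative eigenvalues of $-h^2\Delta-U$, counted with spin, is $-Z(\frac25c_{\rm TF}^{-3/2}\int U^{5/2}+o(1))$. Letting first $Z\to\infty$ and then $\ell\to0$, we find
\begin{multline*}
\liminf Z^{-1}\Big(\langle\Psi,\cH_N\Psi\rangle-t\int\zeta\rho_\Psi\Big)\\
\ge-\frac25c_{\rm TF}^{-3/2}\int(\varphi_\lambda-\mu+t\zeta)_+^{5/2}-\mu\lambda-\frac12\int\rho_\lambda(G*\rho_\lambda).
\end{multline*}
The right side equals $\mathcal E(\rho_\lambda)-t\int\zeta\rho_\lambda+o(t)$ as $t\to0$. Comparing with the upper bound, for both signs of $t$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:kernel}]
Choose a smooth concave function $\Theta$ on $(0,\infty)$ with $\Theta(t)=t$ for $t\le1$ and $\Theta'(t)=t^{-1-2/s}$ for $t\ge2$. Define $G_1=\Theta(G)$. Near the origin $G_1$ equals a constant minus $\frac s2|x|^2$, so it is smooth. It is strictly decreasing in $|x|$, and $\kappa=s(\Theta(G)-G\Theta'(G))$. The stated properties of $G_1$ and $\kappa$ follow.

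Put $g=\cL G_1$. This function is smooth and radial, and $g(0)>0$ because $G_1$ is maximal at $0$. For $x\ne0$ we have $\cL G(x)=0$, so by concavity
\[
g(x)=\int\Big[\Theta(G(x))+\Theta'(G(x))\big(G(y)-G(x)\big)-\Theta(G(y))\Big]J(x-y)\d y>0 .
\]
The function $k=G-G_1$ is non-negative, integrable and supported in the unit ball. For $|x|>1$ we have $g=J*k$, which gives the bounds on $g$ and $\nabla g$. Finally $\widehat g=1-\widehat k/\widehat G$, where $\widehat G(p)$ is a positive multiple of $|p|^{-\alpha}$. Hence $\int g=1$ and $G*g=G_1$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:scales}]
We drop the index $j$ and write
\[
Y(\tau)=S(\ell_\tau)+8F/c_0,\qquad t(\tau)=t_j(\ell_\tau).
\]
Since $\kappa_\ell=-\ell\,\partial_\ell G_\ell$, we have $Y'=-t\log n\le0$. If the lemma fails, then
\begin{equation}\label{eq:fails}
\int_\delta^\gamma\frac Y{F+t}\d\tau\le\frac\gamma{c_0}.
\end{equation}
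On $[\delta,2\delta]$ we have $Y\ge Y(2\delta)$ and, by (\ref{eq:t}), $F+t\le Cn^{5\delta}F$. So (\ref{eq:fails}) gives $Y(2\delta)\le Cn^{5\delta}F\le n^{6\delta}F$ if $n_0$ is large. As $Y(\gamma)\ge F$, we obtain
\[
\int_{2\delta}^\gamma\frac{F+t}Y\d\tau\le\frac{c_0\gamma}8+\frac1{\log n}\log\frac{Y(2\delta)}{Y(\gamma)}\le\frac{c_0\gamma}8+6\delta\le\frac{c_0\gamma}4 .
\]
Together with (\ref{eq:fails}) and the Cauchy--Schwarz inequality, this yields $(\gamma-2\delta)^2\le\gamma^2/4$. That is impossible, because $\delta\le\gamma/48$.
\end{proof}

\end{document}
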